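\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\av}{\mathsf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\F}{\mathrm{F}}

\title{\bf Max-Affine Regression in Polynomial Time\\ under Arbitrary Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that a maximum of a fixed number $K$ of affine functions can be learned from noisy observations in polynomial time, with no condition on the regressors other than boundedness. The method rests on a rank-one tensor that is common to all regimes, and it reduces each forecast to a univariate problem. Its root mean squared error after $T$ observations is $O(KT^{-1/(4K)})$ in every dimension, and a reduction from sparse noisy parities indicates that the exponent in the running time must grow linearly in $K$. The result covers sums of a fixed number of rectified linear units. The same procedure forecasts discontinuous piecewise affine models without an optimization oracle, and under smooth designs it leads to a polynomial-time estimator with the parametric rate.
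\end{abstract}

\section{Introduction}

Piecewise affine regression data are pairs $(x_t,y_t)\in\R^d\times\R$, $t=1,\ldots,T$, in which the mean of $y_t$ is given by one of $K$ affine functions, and $x_t$ determines which one. Such data arise in threshold autoregression \citep{Tong90}, in convex regression \citep{MagnaniBoyd09,HannahDunson13} and in the control of systems with contact \citep{Block23}. The basic continuous example is the max-affine model
\begin{equation}\label{model}
y_t=f(x_t)+\xi_t,\qquad f(x)=\max_{1\le j\le K}\ell_j(x),
\end{equation}
where $\ell_1,\ldots,\ell_K$ are unknown affine functions and $\xi_t$ is noise. A positive combination of $k$ rectified linear units (ReLUs) has this form with $K=2^k$.

Most of what is known about computation in \eqref{model} concerns special designs. \citet{Ghosh19} and \citet{KimLee24} prove local convergence of alternating minimization and of gradient methods for a broad class of designs, but the spectral initialization on which they rely is justified for Gaussian regressors. For positive combinations of ReLUs, \citet{DDWZ26} and \citet{Zheng26} recently obtained running times that are polynomial even in $k$, again for Gaussian regressors.

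In contrast, little is available when the design is arbitrary. A single ReLU can be learned in polynomial time \citep{Kakade11}. For max-affine functions and sums of ReLUs with bounded weights, the kernel method of \citet{Goel17} tolerates arbitrary responses but takes time exponential in a power of $1/\varepsilon$, where $\varepsilon$ is the target error. \citet{Goel21} show that noiseless data do not remove this exponential dependence if the output must be a network of the same size, already for two units, under the Gap Exponential Time Hypothesis. This leaves the following problem. \emph{For fixed $K$, can a correctly specified model \eqref{model} be learned in time polynomial in $d$ and $1/\varepsilon$ under every design, when the predictor may take any form?} To our knowledge it has been open even for a sum of two ReLUs. There is a parallel gap for discontinuous models, where the forecasting method of \citet{Block23} calls an oracle for an intractable least squares problem.

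Our argument has a parallel in the threshold tensor factor model of \citet{BCH25}. They separate a high-dimensional regime-switching problem into two parts. The first is a structure in Canonical Polyadic (CP) form that is the same in all regimes and can therefore be estimated with the switching ignored. The second is univariate, and first-stage errors affect its regime assignments only in a narrow band around the thresholds. Model \eqref{model} has no factor structure, but we show that a similar separation is available after the observations are raised to a tensor power. The parameter estimator of Theorem~\ref{thm:par} follows their two-step plan, with a similar band argument.

The answer to the problem is yes. For independent, identically distributed (i.i.d.) noise with known moments, error $\varepsilon$ is reached with $O(K/\varepsilon)^{4K}$ observations and $d\,(K/\varepsilon)^{O(K)}$ operations. If the moments are unknown, the exponent in the running time becomes $O(K^2)$. The regressors may be dependent, nonstationary, degenerate or chosen by an adversary, and the pieces need not be separated. We also remove the oracle for discontinuous models with such noise, and we estimate the parameters of \eqref{model} at the parametric rate under smooth designs that need not be Gaussian.

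Several ingredients are borrowed. Multiplying the regime equations together is the algebraic approach to switched systems of \citet{Vidal03}, which \citet{Hojjatinia20} adapted to noisy data. \citet{Marx21} recover a function from the moments of its graph. Unbiased estimation of powers of a mean is classical \citep{Stefanski89}. Our update rule is an instance of approachability \citep{Blackwell56} and defensive forecasting \citep{Vovk05}, and \citet{FarinaPerdomo26} use the latter to match conditional moments. What we add is the observation that matching moments of order $O(K)$ forces the forecast to be accurate, with no identification condition on the design.

Section~\ref{sec:model} describes the models and the procedure, and Section~\ref{sec:theory} states the guarantees. Section~\ref{sec:limits} examines how far they can be improved, and Section~\ref{sec:conclusion} lists what remains open. All proofs are in the Appendix.

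\section{Model Setting and Forecasting Procedure}\label{sec:model}

Let $\B$ be the closed unit ball of $\R^d$ and let $K\ge2$. For an affine function $\ell(x)=b_0+b^\top x$, put $\|\ell\|=|b_0|+\|b\|_2$, so that $|\ell|\le\|\ell\|$ on $\B$. We assume throughout that $\|\ell_j\|\le1$ for all $j$. Other bounds are handled by rescaling.

Besides \eqref{model}, we consider the regime-switching model
\begin{equation}\label{pwa}
y_t=f(x_t)+\xi_t,\qquad f(x)=\ell_j(x)\quad\text{if }x\in R_j,
\end{equation}
where $R_1,\ldots,R_K$ is an unknown partition of $\B$ into nonempty convex Borel sets. By the separating hyperplane theorem there are affine functions $w_{ij}=-w_{ji}$, $i\ne j$, with $\|w_{ij}\|=1$ and $w_{ij}\ge0$ on $R_i$. Taking $x_t$ to be lagged values of a bounded series gives a threshold autoregression with unknown regime boundaries.

The two-part structure is easiest to see in \eqref{model} without noise. Write $\ell_j(x)=b_{j0}+b_j^\top x$, let $p_j=(-b_{j0},-b_j,1)$, and let $\circ$ denote the outer product. Then
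\begin{equation}\label{rankone}
P(x,u):=\prod_{j=1}^K\{u-\ell_j(x)\}=\big\langle p_1\circ\cdots\circ p_K,\ (1,x,u)^{\circ K}\big\rangle .
\end{equation}
Whatever the regime, $(1,x_t,y_t)^{\circ K}$ is orthogonal to the same rank-one tensor $p_1\circ\cdots\circ p_K$. The first step ignores the regimes and records the linear span of the past tensors. The second step is univariate: it predicts the largest $u$ for which $(1,x_t,u)^{\circ K}$ lies in that span, if there is one. Every such $u$ is a root of $P(x_t,\cdot)$ and so is at most $f(x_t)$. Hence the prediction is exact unless the new observation enlarges the span, which happens at most $\binom{d+K+1}{K}$ times. The rank-one tensor never has to be identified.

The procedure below is a stable version of this argument that allows for noise. Put $m=4K$, $q=2K$ and
\[
z_t=(1,x_t)/\sqrt2,\qquad \psi(u)=(1,u,\ldots,u^q)^\top,\qquad a\wedge b=ab^\top-ba^\top .
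\]
Let $\nu_0=1,\nu_1,\ldots,\nu_q$ be the moments of the noise. Define $c_0=1$ and then $c_1,\ldots,c_q$ by $\sum_{j=0}^k\binom kj c_j\nu_{k-j}=0$ for $1\le k\le q$. Set
\begin{equation}\label{appell}
h_k(y)=\sum_{j=0}^k\binom kj c_jy^{k-j},\qquad h(y)=(h_0(y),\ldots,h_q(y))^\top .
\end{equation}
The vector $h(y_t)$ is an unbiased estimate of $\psi(f(x_t))$; see Lemma~\ref{lem:noise}.

At time $t$ we choose a probability distribution $\mu_t$ on the grid $U=\{-1+2i/T:0\le i\le T\}$, and we write $\bar\psi_t=\int\psi\,d\mu_t$. The past is summarized by the tensor
\[
\cS_t=\sum_{s<t}z_s^{\circ m}\circ\{h(y_s)\wedge\bar\psi_s\}.
\]
First, we contract $\cS_t$ with $z_t$ in each of its first $m$ modes. This gives the skew-symmetric matrix
\begin{equation}\label{contract}
C_t=\sum_{s<t}(z_s^\top z_t)^m\,h(y_s)\wedge\bar\psi_s ,
\end{equation}
which is computed without forming $\cS_t$. Second, we find $\mu_t$ such that
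\begin{equation}\label{game}
\psi(u)^\top C_t\bar\psi_t\le (q+1)\|C_t\|_\F/T\qquad\text{for all }u\in U,
\end{equation}
and we forecast $\hat y_t=\int v\,\mu_t(dv)$.

Condition \eqref{game} can always be met. The zero-sum game on $U\times U$ with payoff $\psi(u)^\top C_t\psi(v)$ is skew-symmetric and so has value zero. Its payoffs are bounded by $(q+1)\|C_t\|_\F$. The deterministic multiplicative weights method therefore reaches the accuracy \eqref{game} in $O(T^2\log T)$ iterations \citep{FreundSchapire99}. The whole procedure uses $O(dT^2+K^2T^4\log T)$ operations on real numbers.

We measure accuracy by
\[
\mathcal R_T=\Big[\frac1T\sum_{t=1}^T\E\{\hat y_t-f(x_t)\}^2\Big]^{1/2}.
\]
Let $\hat f_t(x)$ be the forecast that would be made at time $t$ if $x_t$ were equal to $x\in\R^d$, and let $\hat f=T^{-1}\sum_t\hat f_t$. For i.i.d.\ observations and an independent copy $x$ of $x_1$, convexity gives
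\begin{equation}\label{batch}
\E\{\hat f(x)-f(x)\}^2\le\mathcal R_T^2 .
\end{equation}
Thus a bound on $\mathcal R_T$ is also a distribution-free learning guarantee in the usual sense.

\section{Theoretical Properties of the Estimators}\label{sec:theory}

We begin with notation. The letter $C$ denotes an absolute constant. For a polynomial $A$, $\|A\|_1$ is the sum of the absolute values of its coefficients; this norm is submultiplicative. Let $(\cF_t)$ be a filtration such that $x_1,\ldots,x_t$ and $y_1,\ldots,y_{t-1}$ are $\cF_t$-measurable. For a bounded function $G$, write
\[
\av\, G(x,v)=\frac1T\sum_{t=1}^T\E\int G(x_t,v)\,\mu_t(dv).
\]
This is the expectation under a probability distribution for $(x,v)$. Jensen's inequality gives $\mathcal R_T^2\le\av\{f(x)-v\}^2$.

\begin{assumption}\label{as:design}
The regressors satisfy $x_t\in\B$ for all $t$.
\end{assumption}

\begin{assumption}\label{as:noise}
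There are constants $\nu_1=0,\nu_2,\ldots,\nu_{2K}$ and a known $\sigma\ge1$ such that, for all $t$,
\[
\E(\xi_t^k\mid\cF_t)=\nu_k\quad(1\le k\le 2K),\qquad \E(|\xi_t|^k\mid\cF_t)\le k!\,\sigma^k\quad(1\le k\le4K).
\]
\end{assumption}

\begin{assumption}\label{as:smooth}
In model \eqref{model}, the pairs $(x_t,\xi_t)$ are i.i.d., and $\xi_t$ is independent of $x_t$. There are known constants $L\ge1$ and $\pi_0,\Delta\in(0,1]$ such that
\begin{enumerate}
\item[(i)] $x_t$ has a density $p$ with $\int|p(x+a)-p(x)|\,dx\le L\|a\|_2$ for all $a\in\R^d$;
\item[(ii)] each set $R_j=\{x\in\B:\ell_j(x)>\ell_k(x)\text{ for all }k\ne j\}$ has probability at least $\pi_0$, and $\|\ell_j-\ell_k\|\ge\Delta$ for $j\ne k$.
\end{enumerate}
\end{assumption}

Assumption~\ref{as:design} is the only condition on the design in our main theorem. Assumption~\ref{as:noise} holds, for some $\sigma$, whenever the noise is i.i.d., centered, independent of $\cF_t$ and has $4K$ moments. It includes the noiseless case, but it excludes a variance that depends on the regime. We treat the $\nu_k$ as known until Proposition~\ref{prop:unknown}.

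Assumption~\ref{as:smooth} is used only for parameter estimation. Part (i) holds with $L=d$ for the uniform distribution on a cube inscribed in $\B$, and it is preserved by adding an independent vector. Part (ii) requires that every piece be visible in the data.

The first result does not use the form of $f$. It says that, as far as moments of low order can tell, the true mean and a draw from $\mu_t$ are exchangeable.

\begin{proposition}\label{prop:sym}
Suppose that Assumptions~\ref{as:design} and~\ref{as:noise} hold and that $y_t=f(x_t)+\xi_t$ for a Borel function $f:\B\to[-1,1]$. Let $\theta(x)$ be any finite vector of affine functions, each of norm at most one. Let $A(\theta,u,v)$ be a polynomial of total degree at most $4K$ in $\theta$ and degree at most $2K$ in each of $u$ and $v$, with $A(\theta,u,v)=-A(\theta,v,u)$. Then
\[
\big|\av\, A(\theta(x),f(x),v)\big|\le\delta_T\|A\|_1,\qquad \delta_T=(60\sigma K)^{2K}T^{-1/2}.
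\]
The bound remains true if $c_1,\ldots,c_q$ in \eqref{appell} are replaced by numbers within $1/T$ of them.
\end{proposition}

The procedure does not know $\theta$ or $A$, so both may depend on the true parameters. To bound the error it is enough to exhibit antisymmetric polynomials that detect a wrong forecast. Theorems~\ref{thm:max} and~\ref{thm:pwa} do this for the two models.

\begin{theorem}\label{thm:max}
Consider model \eqref{model} under Assumptions~\ref{as:design} and~\ref{as:noise}. For every $d$ and $T$,
\begin{equation}\label{rate}
\mathcal R_T\le 240\,\sigma K\,T^{-1/(4K)} .
\end{equation}
Hence error $\varepsilon\in(0,1)$ is attained with $\lceil(240\sigma K/\varepsilon)^{4K}\rceil$ observations and $d\,(\sigma K/\varepsilon)^{O(K)}$ operations.

More generally, let $f:\B\to[-1,1]$ be the largest eigenvalue of a symmetric $K\times K$ matrix whose entries are affine functions of norm at most one. Then \eqref{rate} holds with $K^2$ in place of the factor $K$.
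\end{theorem}

\begin{theorem}\label{thm:pwa}
Consider model \eqref{pwa} under Assumptions~\ref{as:design} and~\ref{as:noise}. For $0<\gamma\le1$, let $N_\gamma$ be the set of $x$ such that $|w_{ij}(x)|<\gamma$ or $|\ell_i(x)-\ell_j(x)|<\gamma$ for some $i\ne j$. Then
\begin{equation}\label{pwa1}
\mathcal R_T^2\le\frac{(960\sigma K)^{2K}}{\gamma^{4K}\sqrt T}+\frac4T\sum_{t=1}^T\P(x_t\in N_\gamma).
\end{equation}
Suppose further that $e^\top x_t$ has a density bounded by $L\ge1$ for every $t$ and every unit vector $e$, and that $\|\ell_i-\ell_j\|\ge\Delta$ for $i\ne j$, where $0<\Delta\le 1$. Then
\begin{equation}\label{pwa2}
\mathcal R_T^2\le C\sigma K^3L\Delta^{-1}\,T^{-1/(8K+2)} .
\end{equation}
\end{theorem}

Theorem~\ref{thm:max} settles the problem posed in the Introduction. If $\alpha_i\ge0$, $\sum_i\alpha_i\le1$ and $g_1,\ldots,g_k$ are affine with norm at most one, then
\[
\sum_{i=1}^k\alpha_i\max\{g_i,0\}=\max_{S\subset\{1,\ldots,k\}}\sum_{i\in S}\alpha_ig_i .
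\]
Such networks are therefore learnable in polynomial time for every fixed $k$ and every design. The exponential lower bound of \citet{Goel21} for sums of ReLUs is thus a consequence of prescribing the form of the output. The eigenvalue statement covers the spectrahedral regression model of \citet{OReilly23}.

The conditions for \eqref{pwa2} are the directional smoothness and gap conditions of \citet{Block23}. They obtain regret of order $T^{35/36}$ by calling a least squares oracle, and they allow vector responses and more general noise. Our regret $T\mathcal R_T^2$ has a worse exponent, but for fixed $K$ it is sublinear and is attained in polynomial time without an oracle.

The moments of the noise need not be known.

\begin{proposition}\label{prop:unknown}
Suppose that only $K$ and $\sigma$ are known. There is a weighted average of $(\sigma K)^{O(K^2)}T^{O(K)}$ copies of the procedure for which the bounds on $\mathcal R_T^2$ given by Theorems~\ref{thm:max} and~\ref{thm:pwa} hold with the additional term $C\sigma K\{\log(\sigma KT)/T\}^{1/2}$. In particular, \eqref{rate} holds with a larger absolute constant, and error $\varepsilon$ is attained with $d\,(\sigma K/\varepsilon)^{O(K^2)}$ operations.
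\end{proposition}

Finally, under a smooth design the predictor $\hat f$ can serve as the first stage of a two-step estimator. It locates the regimes up to a narrow band. Once the band is discarded, least squares within each regime has the rate that it would have if the regimes were observed.

\begin{theorem}\label{thm:par}
Consider model \eqref{model} under Assumptions~\ref{as:design}--\ref{as:smooth}, and let $n_0=\{\sigma KdL/(\pi_0\Delta)\}^{CK}$ with $C$ sufficiently large. For $n\ge n_0$, an algorithm using $2n$ observations and a number of operations polynomial in $n$ returns affine functions $\hat\ell_1,\ldots,\hat\ell_K$ with the following property. With probability at least $2/3$, after relabeling,
\[
\sum_{j=1}^K\int_{R_j}\{\hat\ell_j(x)-\ell_j(x)\}^2p(x)\,dx\le\frac{40\,\nu_2K(d+1)}{n}.
\]
\end{theorem}

This supplies a global guarantee for a class of non-Gaussian designs, where the results of \citet{Ghosh19} and \citet{KimLee24} are local. For Gaussian designs their sample size requirements are much smaller than $n_0$.

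\section{Computational Limits}\label{sec:limits}

The exponent in Theorem~\ref{thm:max} is linear in $K$. To see why, consider the sparse noisy parity problem, which \citet{Goel17} used for a related purpose. One observes independent uniform vectors $x'\in\{-1,1\}^D$ with labels $\chi(x')=\prod_{i\in S}x_i'$, each flipped independently with probability $1/4$. The unknown set $S$ has size $K-1$.

\begin{proposition}\label{prop:lower}
Suppose that an algorithm learns model \eqref{model} to error $\varepsilon$, in the sense of the left side of \eqref{batch}, for every i.i.d.\ design on $\B$ and for Laplace noise of known scale at most one. Suppose that learning and evaluating the predictor take time $\tau(d,\varepsilon)$. Then $\chi$ can be predicted with error probability at most $1/16$ in time $O(D^2)\,\tau\big(D+D^2,1/(32DK^2)\big)$.
\end{proposition}

All known algorithms for this problem take time $D^{\Omega(K)}$ \citep[see][]{Valiant15}, and it is commonly conjectured that this is necessary. Under that conjecture, no method for \eqref{model} runs in time $C_K(d/\varepsilon)^{o(K)}$. The exponent in Theorem~\ref{thm:max} then has the optimal order.

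The separation of the pieces in Theorem~\ref{thm:pwa} is also hard to remove. Take $K=3$, let $R_1$ be an intersection of two halfspaces, and put $\ell_1=1$ and $\ell_2=\ell_3=0$. Learning this model is learning an intersection of two halfspaces, for which a polynomial-time distribution-free algorithm remains open \citep{DKMRT26}. Even with a margin, the algorithm of \citet{KlivansServedio08} takes time quasi-polynomial in the inverse margin. Convexity of $f$ is what allows Theorem~\ref{thm:max} to avoid this obstacle.

\section{Conclusions}\label{sec:conclusion}

We have shown that max-affine regression with a fixed number of pieces is tractable under every bounded design. A tensor relation shared by all regimes confines the forecast from above, and a univariate comparison does the rest.

The results concern computational complexity. The constants are large, and we have not studied the procedure numerically. We do not know whether polynomial time is possible when the noise distribution varies arbitrarily with the regressor. For positive combinations of $k$ ReLUs our exponent is of order $2^k$, and it would be of interest to reduce it to a power of $k$.

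\appendix
\section{Proofs of Main Theorems}

Throughout, $H=(5q\sigma)^q$ and $\kappa=q+1\le H$. Two auxiliary lemmas are proved at the end.

\begin{proof}[\bf Proof of Proposition \ref{prop:sym}]
We treat the version with perturbed coefficients and still write $h$ for the resulting vector. Let $r_t=\E\{h(y_t)\mid\cF_t\}-\psi(f(x_t))$. By Lemma~\ref{lem:noise}, every coordinate of $r_t$ is at most $H/T$ in absolute value, and $\E\{\|h(y_t)\|_2^2\mid\cF_t\}\le4\kappa H^2$.

We first bound the size of $\cS_{T+1}$. Put $\mathcal D_t=\cS_{t+1}-\cS_t$. By \eqref{contract} and skew-symmetry,
\[
\langle\cS_t,\mathcal D_t\rangle=\langle C_t,h(y_t)\wedge\bar\psi_t\rangle=2h(y_t)^\top C_t\bar\psi_t .
\]
The quantities $\cS_t$, $C_t$ and $\bar\psi_t$ are $\cF_t$-measurable. Also $\|\bar\psi_t\|_2\le\sqrt\kappa$, and $\|C_t\|_\F\le\|\cS_t\|_\F$ because $\|z_t\|_2\le1$. Some $u\in U$ is within $1/T$ of $f(x_t)$, and for this point $\|\psi(u)-\psi(f(x_t))\|_2\le q\sqrt\kappa/T$. Therefore \eqref{game} gives
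\[
\E\{h(y_t)^\top C_t\bar\psi_t\mid\cF_t\}\le\frac{\kappa+q\kappa+\kappa H}{T}\|C_t\|_\F\le\frac{2\kappa H}{T}\|\cS_t\|_\F .
\]
Since $\|a\wedge b\|_\F^2\le2\|a\|_2^2\|b\|_2^2$, we also have $\E(\|\mathcal D_t\|_\F^2\mid\cF_t)\le8\kappa^2H^2$. It follows that
\[
\E(\|\cS_{t+1}\|_\F^2\mid\cF_t)\le\|\cS_t\|_\F^2+\frac{8\kappa H}{T}\|\cS_t\|_\F+8\kappa^2H^2\le\Big(1+\frac1T\Big)\|\cS_t\|_\F^2+24\kappa^2H^2 .
\]
Starting from $\cS_1=0$, we obtain $\E\|\cS_{T+1}\|_\F^2\le24(e-1)\kappa^2H^2T$, and hence
\begin{equation}\label{size}
\E\|\cS_{T+1}\|_\F\le7\kappa H\sqrt T .
\end{equation}

Next, let $\theta^\alpha$ be a monomial of degree at most $m$. An affine function $b_0+b^\top x_t$ of norm at most one is the inner product of $z_t$ with $\sqrt2(b_0,b)$, a vector of length at most $\sqrt2$. This applies in particular to the constant function $1$, with which we pad the monomial to $m$ factors. Thus $\theta(x_t)^\alpha=\langle\cU,z_t^{\circ m}\rangle$ for a nonrandom rank-one tensor $\cU$ with $\|\cU\|_\F\le2^{m/2}=4^K$.

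For $0\le i,j\le q$, let $E_{ij}$ be the matrix with a single entry $1$ in position $(i,j)$. Conditioning on $\cF_t$ term by term gives
\[
\Big|\frac1T\E\langle\cS_{T+1},\cU\circ E_{ij}\rangle-\av\,\theta(x)^\alpha\{f(x)^iv^j-v^if(x)^j\}\Big|\le\frac{2H}{T}.
\]
Together with \eqref{size}, this yields
\[
\big|\av\,\theta(x)^\alpha\{f(x)^iv^j-v^if(x)^j\}\big|\le\frac{9\cdot4^K(2K+1)(10K\sigma)^{2K}}{\sqrt T}\le\delta_T,
\]
where we used $9(2K+1)\le9^K$ for $K\ge2$. Every admissible $A$ is a linear combination of the polynomials $\theta^\alpha(u^iv^j-v^iu^j)$, $i>j$, with coefficients of total absolute value $\|A\|_1/2$. The proposition follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:max}]
Put $\rho=\delta_T^{1/(2K)}=60\sigma KT^{-1/(4K)}$. We must show that $\mathcal R_T\le4\rho$. Since $\mathcal R_T\le2$, we may assume $\rho\le1$. We abbreviate $f(x)$ to $f$.

The first step uses the relation \eqref{rankone}, which does not involve the regime. Take $\theta=(\ell_1,\ldots,\ell_K)$ and
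\[
P(\theta,u)=\prod_{j=1}^K(u-\theta_j),\qquad A(\theta,u,v)=P(\theta,v)^2-P(\theta,u)^2 .
\]
The polynomial $A$ is admissible in Proposition~\ref{prop:sym}, and $\|A\|_1\le2\cdot4^K$. We have $P(\theta(x),f)=0$. If $v>f$, every factor of $P(\theta(x),v)$ is at least $v-f$. Consequently,
\begin{equation}\label{over}
\av\,(v-f)_+^{2K}\le\av\, P(\theta(x),v)^2\le2\cdot4^K\delta_T\le(3\rho)^{2K}.
\end{equation}
As $2K\ge3$, H\"older's inequality gives $\av\,(v-f)_+^3\le27\rho^3$.

The second step is univariate. Proposition~\ref{prop:sym} applied to $(u-v)^3$ gives $\av\,(f-v)^3\le8\delta_T\le8\rho^3$. Hence
\[
\av\,|f-v|^3=\av\,(f-v)^3+2\,\av\,(v-f)_+^3\le62\rho^3,
\]
and $\mathcal R_T\le(\av\,|f-v|^3)^{1/3}\le4\rho$. The operation count follows from Section~\ref{sec:model}.

For the eigenvalue model, let $\theta$ list the entries of the matrix $\Theta$, and take $P(\theta,u)=\det(uI-\Theta)$. All roots of $P(\theta(x),\cdot)$ are real and $f$ is the largest, so the same argument applies. Now $\|P\|_1\le K!\,2^K\le(2K)^K$, and \eqref{over} holds with $K\rho$ in place of $\rho$. This gives $\mathcal R_T\le4K\rho$.
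\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:pwa}]
Let $\theta$ consist of the values $a_j=\ell_j(x)$ and the values $w_{ij}(x)$, $i<j$. Put
\[
Q_i(u)=\prod_{k\ne i}(u-a_k),\qquad A(\theta,u,v)=\sum_{i\ne j}w_{ij}\,Q_i(u)^2Q_j(v)^2 .
\]
Because $w_{ji}=-w_{ij}$, the polynomial $A$ is antisymmetric. Its degree is $4K-3$ in $\theta$ and $2K-2$ in each of $u$ and $v$, and $\|A\|_1\le K^216^K$.

Suppose that $x\in R_g$, so that $f(x)=a_g$. Then $Q_i(a_g)=0$ for $i\ne g$, and for every $v$,
\[
A(\theta,a_g,v)=Q_g(a_g)^2\sum_{j\ne g}w_{gj}(x)\,Q_j(v)^2\ge0 .
\]
If also $x\notin N_\gamma$, then $Q_g(a_g)^2\ge\gamma^{2K-2}$ and $w_{gj}(x)\ge\gamma$ for $j\neq g$. Among the indices other than $g$, choose $j$ so that $a_j$ is nearest to $v$. For $k\notin\{g,j\}$ we have $\gamma\le|a_j-a_k|\le2|v-a_k|$. Hence $Q_j(v)^2\ge(v-a_g)^2(\gamma/2)^{2K-4}$. We have shown that, for all $x\in\B$ and all $v$,
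\[
A(\theta(x),f(x),v)\ge4^{-K}\gamma^{4K}\{f(x)-v\}^2\,1\{x\notin N_\gamma\}.
\]
By Proposition~\ref{prop:sym} and $K^2\le4^K$,
\[
\av\,\{f(x)-v\}^21\{x\notin N_\gamma\}\le256^K\gamma^{-4K}\delta_T .
\]
On $N_\gamma$ the squared error is at most $4$. This proves \eqref{pwa1}.

Under the further conditions, Lemma~\ref{lem:band} gives $\P(x_t\in N_\gamma)\le6K^2L\gamma/\Delta$. Take $\gamma=(960\sigma K)^{1/2}T^{-1/(8K+2)}$. If $\gamma>1$, then \eqref{pwa2} follows from $\mathcal R_T\le2$. Otherwise the first term of \eqref{pwa1} equals $T^{-1/(8K+2)}$, and \eqref{pwa2} follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:unknown}]
By Lemma~\ref{lem:noise}, $|c_j|\le H$. Run one copy of the procedure for each vector of $q$ coefficients in $[-H,H]$ that are multiples of $1/T$. There are $N\le(3HT)^q$ copies. Proposition~\ref{prop:sym} applies to at least one of them, say copy $i_*$, and therefore so do Theorems~\ref{thm:max} and~\ref{thm:pwa}.

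Let $\hat y_{t,i}\in[-1,1]$ be the forecast of copy $i$, and put $G_{t,i}=\hat y_{t,i}^2-2\hat y_{t,i}y_t$. Forecast $\sum_i\omega_{t,i}\hat y_{t,i}$, with weights $\omega_{t,i}$ proportional to $\exp(-\eta\sum_{s<t}G_{s,i})$. Hoeffding's lemma gives the standard pathwise bound \citep[Section~2.2]{CBL06}
\[
\sum_t\sum_i\omega_{t,i}G_{t,i}-\sum_tG_{t,i_*}\le\frac{\log N}{\eta}+\frac\eta2\sum_t\max_iG_{t,i}^2 .
\]
Here $\E(G_{t,i}\mid\cF_t)=\{\hat y_{t,i}-f(x_t)\}^2-f(x_t)^2$, and $\E\max_iG_{t,i}^2\le\E(1+2|y_t|)^2\le36\sigma^2$. Take expectations and set $\eta=\sigma^{-1}(\log N/T)^{1/2}$. By convexity, the value of $\mathcal R_T^2$ for the average exceeds that for copy $i_*$ by at most $19\sigma(\log N/T)^{1/2}$. Finally, $\log N\le CK^2\log(\sigma KT)$, and the additional term is at most $C\sigma^2K^2T^{-1/(2K)}$ because $K\ge2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:par}]
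Let $c>0$ be a small absolute constant, and set
\[
\eta=\frac{c\pi_0^3\Delta}{KL^3},\quad N=\Big\lceil\frac{\log(20K)}{\pi_0}\Big\rceil,\quad
\omega=\frac{c}{NdK^2L},\quad \tau=\frac{\eta\omega}{5\sqrt d},\quad \varepsilon^2=\frac{c\tau^2}{Nd}.
\]
Assumption~\ref{as:smooth}(i) gives, for every Borel set $V$ and every $a\in\R^d$,
\begin{equation}\label{shift}
|\P(x+a\in V)-\P(x\in V)|\le L\|a\|_2 .
\end{equation}
Taking $V$ to be a halfspace shows that Lemma~\ref{lem:band} applies. It also shows that $x$ and $x+a$ lie on different sides of a given hyperplane with probability at most $L\|a\|_2$, since the events $\{x\in V\}$ and $\{x+a\in V\}$ are then nested.

\emph{First stage.} Use Theorem~\ref{thm:max} and \eqref{batch} to compute $\hat f$ with $\E\{\hat f(x)-f(x)\}^2\le\varepsilon^2$. Take $N$ further design points. These two steps use at most $n_0$ observations. For each of the $N$ points $x$, compute the affine function $\tilde\ell$ that agrees with $\hat f$ at $x,x+\omega e_1,\ldots,x+\omega e_d$, where $e_i$ are the coordinate vectors.

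Call $x$ good if these $d+1$ points lie in a single set $R_j$ and $|\hat f-f|\le\tau$ at each of them. Apply Markov's inequality, and apply \eqref{shift} conditionally on $\hat f$. The probability that some one of the $N$ points is not good is at most
\[
N(d+1)\{\varepsilon^2/\tau^2+(K^2+1)L\omega\}\le6c\le1/20 .
\]
For a good point in $R_j$, the gradient of $\tilde\ell-\ell_j$ has length at most $2\tau\sqrt d/\omega$, and its intercept is at most $\tau+2\tau\sqrt d/\omega$ in absolute value. Hence $\|\tilde\ell-\ell_j\|\le\eta$. The probability that some $R_j$ contains none of the $N$ points is at most $Ke^{-N\pi_0}\le1/20$.

Suppose that neither failure occurs. Since $\eta<\Delta/4$, two of the computed functions are within $2\eta$ of each other exactly when they approximate the same piece. Keeping one from each group gives $\tilde\ell_1,\ldots,\tilde\ell_K$ with $\|\tilde\ell_j-\ell_j\|\le\eta$ after relabeling. We condition on such an outcome, which has probability at least $9/10$.

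\emph{Second stage.} Define
\[
\tilde R_j=\{x\in\B:\tilde\ell_j(x)>\tilde\ell_k(x)+2\eta\text{ for all }k\ne j\}.
\]
Among $n$ fresh observations, let $\hat\ell_j$ be the least squares fit to those with $x_t\in\tilde R_j$. We have $\tilde R_j\subset R_j$, so none of these observations is misclassified. On $R_j\setminus\tilde R_j$ we have $|\ell_j-\ell_k|\le4\eta$ for some $k\ne j$. By Lemma~\ref{lem:band}, for $c$ small enough,
\[
\P(x\in R_j\setminus\tilde R_j)\le24KL\eta/\Delta\le\lambda:=\pi_0^3/(2304L^2).
\]
In particular, $\tilde R_j$ has probability at least $\pi_0/2$. Lemma~\ref{lem:band} with $\gamma=\pi_0/(24L)$ then shows that, for every affine $\ell$,
\[
\int_{\tilde R_j}\ell^2p\ \ge\ \frac{\pi_0}{4}\gamma^2\|\ell\|^2\ =\ \lambda\|\ell\|^2\ \ge\ \int_{R_j\setminus\tilde R_j}\ell^2p .
\]
Write $\bar x=(1,x)$, $\Sigma_j=\int_{R_j}\bar x\bar x^\top p$ and $\tilde\Sigma_j=\int_{\tilde R_j}\bar x\bar x^\top p$. The last display gives $\Sigma_j\preceq2\tilde\Sigma_j$ and $\tilde\Sigma_j\succeq\lambda I$.

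The sample version $\hat\Sigma_j=n^{-1}\sum_t\bar x_t\bar x_t^\top1\{x_t\in\tilde R_j\}$ satisfies $\E\|\hat\Sigma_j-\tilde\Sigma_j\|_\F^2\le4/n$. Since $n\ge n_0\ge160K/\lambda^2$, with probability at least $9/10$ we have $\hat\Sigma_j\succeq\tilde\Sigma_j/2$ for all $j$. Given such a design, the coefficients of $\hat\ell_j$ are unbiased with covariance $\nu_2\hat\Sigma_j^{-1}/n$. The conditional mean of the error in the theorem is therefore
\[
\frac{\nu_2}{n}\sum_{j=1}^K\operatorname{tr}(\Sigma_j\hat\Sigma_j^{-1})\le\frac{4\nu_2K(d+1)}{n}.
\]
By Markov's inequality, the stated bound fails with conditional probability at most $1/10$. The total failure probability is at most $3/10$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:lower}]
Let $k=K-1$ and $s=\sum_{i\in S}x_i'$. The sum $s$ takes its values in the set $J=\{-k,-k+2,\ldots,k\}$ of size $K$, and $\chi(x')=\chi_s$, where $\chi_r=(-1)^{(k-r)/2}$. Distinct elements of $J$ differ by at least $2$, so
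\[
\chi(x')=\max_{r\in J}\{\chi_r-(s-r)^2\}.
\]
Put $x=(x',x'\otimes x')/(2D)$, a point of the unit ball of $\R^{D+D^2}$. Each term in the maximum is an affine function of $x$, with norm at most $1+k^2+2D(2k^{3/2}+k)\le M:=8DK^2$. Thus, on the support of the design, $\chi/M$ is a function of the form \eqref{model}.

It remains to convert the label noise. For $b=\pm1$, let $g_b(y)=\frac14e^{-|y-b|/2}$. Since $g_{-b}/g_b\le e<3$, the function $\tilde g_b=(3g_b-g_{-b})/2$ is a probability density. Given the observed label $b$, draw $y'$ from $\tilde g_b$. Conditionally on $x'$, the density of $y'$ is $\frac34\tilde g_\chi+\frac14\tilde g_{-\chi}=g_\chi$. Hence $y'/M$ equals $\chi/M$ plus independent Laplace noise of scale $2/M\le1$.

Run the algorithm on the pairs $(x,y'/M)$ with $\varepsilon=1/(4M)$. By Markov's inequality, the sign of its predictor differs from $\chi$ with probability at most $M^2\varepsilon^2=1/16$.
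\end{proof}

\begin{lemma}\label{lem:noise}
Suppose that Assumption~\ref{as:noise} holds and $|f|\le1$. For $0\le k\le q$,
\[
|c_k|\le(2q\sigma)^k,\qquad \E\{h_k(y_t)\mid\cF_t\}=f(x_t)^k,\qquad \E\{h_k(y_t)^2\mid\cF_t\}\le H^2 .
\]
Changing each $c_j$ by at most $1/T$ changes $h_k(y_t)$ by at most $H/T$ in conditional $L^2$ norm.
\end{lemma}

\begin{proof}
Writing $u=f(x_t)$ and expanding the powers of $u+\xi_t$, we find
\[
\E\{h_k(y_t)\mid\cF_t\}=\sum_{r=0}^k\binom kr u^{k-r}\sum_{j=0}^r\binom rj c_j\nu_{r-j}=u^k .
\]
The recursion for $c_k$ gives $|c_k|/k!\le\sum_{j<k}\sigma^{k-j}|c_j|/j!$. By induction, $|c_k|\le k!(2\sigma)^k\le(2q\sigma)^k$. For $j\le q$, the conditional $L^2$ norm of $y_t^j$ is at most $(1+2j\sigma)^j\le(3q\sigma)^j$. By the triangle inequality and the binomial theorem, that of $h_k(y_t)$ is at most $(5q\sigma)^k\le H$. In the same way, the perturbation has norm at most $(1+3q\sigma)^k/T\le H/T$.
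\end{proof}

\begin{lemma}\label{lem:band}
Let $x$ be a random point of $\B$, and let $L\ge1$. Suppose that $\P(e^\top x\in I)\le L|I|$ for every unit vector $e$ and every interval $I$ of length $|I|$. Then $\P(|\ell(x)|\le\gamma\|\ell\|)\le6L\gamma$ for every nonzero affine $\ell$ and every $\gamma>0$.
\end{lemma}

\begin{proof}
We may assume that $\gamma<1/3$. Write $\ell(x)=b_0+b^\top x$. If $\|b\|_2\ge\|\ell\|/3$, the event confines $b^\top x/\|b\|_2$ to an interval of length at most $6\gamma$. Otherwise $|\ell(x)|\ge|b_0|-\|b\|_2>\|\ell\|/3$ on $\B$, and the event is empty.
\end{proof}

\end{document}
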